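\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Gradient estimate and cutoff for lozenge tilings]{Gradient estimate and cutoff phenomenon for lozenge tilings with arbitrary boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the tower dynamics of Luby, Randall and Sinclair on lozenge tilings, or equivalently on systems of non-intersecting interfaces. We prove that in every region its semigroup satisfies a pointwise gradient estimate of Li--Yau type. For any number of interfaces of length $N$, with arbitrary endpoints in a window of height $O(N)$, we deduce that the total variation mixing time is
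$$\frac{\log(1+\cV/N)}{2(1-\cos(\pi/N))}+O(N^2),$$
where $\cV$ is the volume between the two extremal configurations. The same formula holds in $L^2$, and twice this value is the mixing time in separation and in $L^\infty$. Thus cutoff holds, with a window of optimal order, and its location depends on the boundary conditions only through $\cV$. The upper bounds extend to all simply connected regions of diameter $O(N)$, for which we also prove a logarithmic Sobolev inequality with constant $O(N^2)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Model and results}
Fix $N\ge3$. Let $\mathbb G$ be the directed graph whose vertices are the pairs $(k,y)$ with $k\in\{0,\dots,N\}$ and $y\in\mathbb Z+k/2$, and whose edges go from $(k,y)$ to $(k+1,y\pm\frac12)$. We call $k$ the column and $y$ the height of the vertex. Given a subgraph $G\subset\mathbb G$ and $n$ pairs of vertices, a \emph{configuration} is a family $x=(x_1,\dots,x_n)$ of vertex-disjoint directed paths of $G$ joining these pairs. We write $x_i(k)$ for the height of the $i$-th path in column $k$. A \emph{flip} is a pair of configurations $e=(x,x')$ such that $x'$ is obtained from $x$ by raising one vertex of one path by one unit.

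A \emph{path system} is a connected component $\Omega$, with $|\Omega|\ge2$, of the graph formed by configurations and flips. Its \emph{volume} $\cV$ is its diameter in this graph. Its \emph{height} $R$ is that of the smallest horizontal strip containing all its paths. We set $M=\max(N,R)$ and denote by $\mu$ the uniform measure on $\Omega$. There are two main examples.
\begin{itemize}
\item \emph{Regions.} The lozenge tilings of a simply connected region of the triangular lattice form a path system, in which the paths cross the lozenges that have vertical sides \cite{Thu90,LRS01}. Seen as stepped surfaces, all tilings lie between a minimal and a maximal one, and $\cV$ is the number of unit cubes between these two.
\item \emph{Free systems.} We say that the system is \emph{free} if $G=\mathbb G$ and all paths run from column $0$ to column $N$. The number of paths and their endpoints are arbitrary. Free systems describe the tilings of trapezoids with arbitrary dents on both vertical sides, that is, skew Gelfand--Tsetlin patterns. The hexagon with sides $a,b,c$ is the free system with $N=a+b$, $n=c$ and consecutive endpoints, and it has $\cV=abc$.
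\end{itemize}

The \emph{tower dynamics} of \cite{LRS01} is the following continuous time Markov chain on $\Omega$. Suppose that a path has a local minimum at an interior vertex $(k,y)$. Let $r\ge1$ be such that the vertices of column $k$ at heights $y,\dots,y+r-1$ are occupied and the one at height $y+r$ is not. At rate $1/(2r)$ these $r$ vertices are raised by one unit, provided that the result is a configuration. Local maxima are lowered by the symmetric rule. The chain is reversible with respect to $\mu$. We write $\cL$ for its generator, $P_t=e^{t\cL}$, and
$$h_t(x,y)=\frac{P_t(x,y)}{\mu(y)}=h_t(y,x).$$

For a free system with $n=1$, this is the Gibbs sampler of an interface with increments $\pm\frac12$. For general $n$ the state is a $2+1$ dimensional interface, but one feature of the one-dimensional Gibbs samplers of \cite{CLL22} survives: the spectral gap of every free system equals
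$$\lambda:=1-\cos(\pi/N),$$
and it is attained by a linear function \cite{Wil04}. We show that the mixing time is universal as well. Consider the four distances
\begin{align*}
d^{\TV}(t)&=\max_x\|P_t(x,\cdot)-\mu\|_{\TV},& d^{(2)}(t)&=\max_x\|h_t(x,\cdot)-1\|_{L^2(\mu)},\\
d^{\sep}(t)&=\max_{x,y}\,(1-h_t(x,y)),& d^{(\infty)}(t)&=\max_{x,y}|h_t(x,y)-1|,
\end{align*}
and the mixing times $T^{\#}(\epsilon)=\inf\{t\ge0: d^\#(t)\le\epsilon\}$. Set
$$t_*=\frac1{2\lambda}\log\Big(1+\frac{\cV}{N}\Big).$$

\begin{theorem}\label{th:cutoff}
For all $K\ge1$ and $\epsilon\in(0,1)$ there is a constant $C=C(K,\epsilon)$ such that every free system with $R\le KN$ satisfies
\begin{align*}
|T^{\TV}(\epsilon)-t_*|+|T^{(2)}(\epsilon)-t_*|&\le CN^2,\\
|T^{\sep}(\epsilon)-2t_*|+|T^{(\infty)}(\epsilon)-2t_*|&\le CN^2.
\end{align*}
\end{theorem}

Hence a sequence of such systems has cutoff in all four distances as soon as $\cV/N\to\infty$. If $\cV/N$ stays bounded, the mixing time is of the order of the relaxation time and there is no cutoff. Nothing is assumed about the regularity of the boundary data or the existence of a limit shape. Frozen facets, cusps and isolated paths are all allowed.

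The upper bounds do not require the system to be free. As usual, we write $\Ent_\mu(g)=\mu(g\log g)-\mu(g)\log\mu(g)$.

\begin{theorem}\label{th:regions}
For every path system with $R\le KN$, and $C=C(K,\epsilon)$,
$$T^{\TV}(\epsilon)\le T^{(2)}(\epsilon)\le t_*+CN^2,\qquad T^{\sep}(\epsilon)\le T^{(\infty)}(\epsilon)\le 2t_*+CN^2 .$$
Moreover, there is a universal constant $C$ such that for every path system and every $f:\Omega\to\mathbb R$,
\begin{equation}\label{eq:lsi}
\Ent_\mu(f^2)\le CM^2\,\mu\big(f(-\cL f)\big).
\end{equation}
\end{theorem}

For free systems with $R=O(N)$ the constant in \eqref{eq:lsi} has the optimal order, since the spectral gap is $\lambda$. Both theorems rest on the next estimate. For a flip $e=(x,x')$ we write $\nabla_eu=u(x')-u(x)$.

\begin{theorem}\label{th:grad}
There is a universal constant $C$ with the following property. For every path system, every non-zero function $f\ge0$, every $t\ge257M^2$ and every flip $e$ in column $k$,
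\begin{equation}\label{eq:grad}
|\nabla_e\log P_tf|\le\frac CM\,\sin\Big(\frac{\pi k}N\Big)\,e^{-\lambda(t-256M^2)} .
\end{equation}
\end{theorem}

The bound is uniform in $f$, and it holds at every configuration, however atypical. For free systems with $R=O(N)$ it is sharp up to a constant, see Proposition \ref{prop:reverse}.

Wilson \cite{Wil04} studied the discrete time version of the chain. At each step it picks an interior vertex of a path and a direction uniformly at random, and performs the corresponding tower move, if there is one, with probability $1/r$.

\begin{corollary}\label{cor:wilson}
On the regular hexagon of side $\ell$, for fixed $\epsilon\in(0,1)$, the discrete time chain has
$$T^{\TV}(\epsilon)=\frac{16}{\pi^2}\,\ell^4\log\ell+O(\ell^4),\qquad T^{\sep}(\epsilon)=\frac{32}{\pi^2}\,\ell^4\log\ell+O(\ell^4).$$
\end{corollary}

These are the two constants conjectured in \cite[Table 1]{Wil04}.

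\begin{remark}
The window $N^2$ in Theorem \ref{th:cutoff} cannot be reduced. Indeed, Proposition \ref{prop:lower} and the general inequality $d^{\sep}(2t)\le4d^{\TV}(t)$ show that, when $\cV/N\to\infty$, none of the four distances tends to zero within a time $O(N^2)$ after its cutoff time.
\end{remark}

\begin{remark}
We do not identify the cutoff profile, and for regions that are not free we prove only the upper bounds. The main computation depends on the rates $1/(2r)$, and does not apply to the dynamics restricted to single flips.
\end{remark}

\subsection{Related works}
Luby, Randall and Sinclair \cite{LRS01} introduced tower moves and proved that they mix in polynomial time. Wilson \cite{Wil04} found the linear eigenfunction recalled in Section \ref{sec:linear}. For regions of diameter $O(N)$ and volume of order $N^3$, his upper bounds are $(3+o(1))t_*$ in total variation and $(6+o(1))t_*$ in separation. For the regular hexagon he proved the lower bound $(\frac12-o(1))t_*$. Laslier and Toninelli \cite{LT18} obtained the hydrodynamic limit of the tower dynamics for smooth profiles. For single flips, a mixing time $N^{2+o(1)}$ was established for planar boundary conditions \cite{CMT12}, for smooth limit shapes \cite{LT23}, and recently for the hexagon \cite{AT26}. These works compare the evolving surface with limit shapes and rely on fine equilibrium estimates.

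For a single path the tower dynamics is the exclusion process on a segment. Lacoin \cite{Lac16} proved cutoff for it in total variation and in separation, and obtained the diffusive window on the circle \cite{Lac17}. The case $n=1$ of Theorem \ref{th:cutoff} gives this window on the segment, while \eqref{eq:lsi} is then the classical diffusive logarithmic Sobolev inequality, see \cite{LY98}. Caputo, Labb\'e and Lacoin proved cutoff for the adjacent walk on the simplex \cite{CLL20} and for one-dimensional $\nabla\varphi$ interfaces with convex potential \cite{CLL22}. The latter paper is our starting point. Its proof combines censoring, the relaxation of a finite skeleton and a coalescent coupling, and it is tied to dimension one. In higher dimension, Ganguly and Gheissari \cite{GG23} proved cutoff for the planar Gaussian free field and pointed to discrete surfaces as an open direction; see also \cite{Bri26}.

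Our method is that of the differential Harnack inequalities of Li and Yau \cite{LY86}: a maximum principle for the gradient of $\log P_tf$. Versions for graphs are known under curvature-dimension conditions \cite{BHL15}. We use no such condition, and our constants do not depend on the number of available moves. The proof of \eqref{eq:lsi} borrows an idea of Caputo, M\"unch and Salez \cite{CMS25}, which is to apply a Lipschitz estimate to the optimizer of a functional inequality.

\subsection{Overview}
We compare the gradient of $\log P_tf$ with that of
$$x\mapsto\sum_{k,i}\log\big(x_i(k)-z_k\big),$$
where $z$ is an auxiliary curve that moves in time. The comparison is imposed only for flips located above $z$. Section \ref{Sec:Tools} contains the key computation. At a flip where the comparison is saturated, the action of the generator is bounded by an expression that depends on the position of the flip, and not on the configuration.

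In Section \ref{Sec:Grad} we choose $z$. Initially it lies above the system, so that the comparison is void and holds for every $f$. It then sweeps through the system in a time $O(M^2)$, after which its inverse distance to the system follows the heat equation. This proves Theorem \ref{th:grad}. A reverse comparison gives a matching lower bound on the gradient. Section \ref{Sec:Lower} derives the lower bounds on the mixing times, and Section \ref{Sec:Upper} the upper bounds and the logarithmic Sobolev inequality.

\section{Main tools}\label{Sec:Tools}

We measure heights from the bottom of the strip containing the system, so that they all lie in $[0,R]$. Note that $2N^{-2}\le\lambda\le 5N^{-2}$.

\subsection{Stacks and holes}\label{sec:stacks}
We say that path $i$ is \emph{flexible} in column $k$ if $x_i(k-1)=x_i(k+1)$. Only flexible paths can move in that column. A \emph{stack} is a maximal family of flexible paths for which these common values are consecutive. A stack of $j$ paths has $j+1$ consecutive vertices of column $k$ at its disposal. It leaves exactly one of them unused, which we call its \emph{hole}.

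The positions of the hole that yield a configuration form an interval $I$, which does not depend on the other holes of the column. In a free system all $j+1$ positions are allowed. The tower moves in column $k$ are exactly the jumps of a hole from a position $w\in I$ to another position $w'\in I$, at rate
$$\frac1{2|w-w'|}.$$
A flip moves a hole down by one unit. In particular, a tower move of length $r$ is a succession of $r$ flips, or of $r$ reversed flips, within $\Omega$.

\subsection{Linear functions and the FKG inequality}\label{sec:linear}
In this subsection the system is free. Then $\Omega$ is a distributive lattice for the pointwise order, with a minimal element $x^-$ and a maximal element $x^+$. Any $x\le y$ are joined by an increasing chain of flips, so $u$ is increasing if and only if $\nabla_eu\ge0$ for all $e$. By the FKG inequality \cite{FKG71}, increasing functions have non-negative covariance under $\mu$.

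Set $S_k(x)=\sum_ix_i(k)$ and
$$\Phi(x)=\sum_{k=1}^{N-1}\sin(\pi k/N)\,S_k(x).$$
A flip in column $k$ increases $\Phi$ by $\sin(\pi k/N)$. Each local minimum in column $k$ gives a move of rate $1/(2r)$ that increases $S_k$ by $r$, and symmetrically for local maxima. Therefore $\cL S_k=\frac12(S_{k-1}+S_{k+1})-S_k$, and summation by parts gives Wilson's identity \cite{Wil04}
\begin{equation}\label{eq:eigen}
\cL\Phi=-\lambda\,(\Phi-\mu(\Phi)).
\end{equation}

The paths of $x^+$ have no local minimum and those of $x^-$ have no local maximum. Hence $k\mapsto S_k(x^+)-S_k(x^-)$ is concave. It vanishes at $0$ and $N$, and its sum is $\cV$. It follows that, for a universal $c>0$,
\begin{equation}\label{eq:volume}
c\,\cV\le\Phi(x^+)-\Phi(x^-)\le\cV .
\end{equation}

\subsection{The generator at a saturated flip}
We return to a general path system. A flip that raises a vertex of column $k$ from $s-\frac12$ to $s+\frac12$ is said to be \emph{located at} $(k,s)$. Given $z=(z_1,\dots,z_{N-1})\in\mathbb R^{N-1}$ and a height $s$, we use the notation
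$$d_m=s-z_m,\qquad\theta_m=\frac1{d_m},\qquad\theta_0=\theta_N=0,\qquad\bar\theta_k=\frac{\theta_{k-1}+\theta_{k+1}}2 .$$
For $f>0$ and a flip $e=(x,x')$ located at $(k,s)$, set
$$\rho_e(f,z)=\frac{d_k-\frac12}{d_k+\frac12}\cdot\frac{f(x')}{f(x)}\quad\text{if }d_k>\tfrac12,\qquad\rho_e(f,z)=0\quad\text{otherwise}.$$
The condition $\rho_e\le1$ bounds $\nabla_e\log f$ from above if $d_k>\frac12$, and is void if not. We will use that
\begin{equation}\label{eq:logB}
\theta_k\le\log\frac{d_k+\frac12}{d_k-\frac12}\le2\theta_k\qquad\text{when }d_k\ge1 .
\end{equation}

\begin{lemma}\label{lem:key}
Let $f>0$, and let $e=(x,x')$ be a flip located at $(k,s)$ such that $\rho_e(f,z)=1$.
\begin{enumerate}[(i)]
\item If $\rho_{e'}(f,z)\le1$ for all flips $e'$, and $\theta_{k\pm1}\in[0,\infty)$, then
\begin{equation}\label{eq:key}
\frac{\cL f(x')}{f(x')}-\frac{\cL f(x)}{f(x)}\le\bar\theta_k-\frac{\theta_k}{1-\theta_k^2/4}.
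\end{equation}
\item If the system is free and $\rho_{e'}(f,z)\ge1$ for all flips $e'$, then the reverse inequality holds in \eqref{eq:key}.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (i). Each move $x\to\tilde x$ contributes its rate times $f(\tilde x)/f(x)-1$ to $\cL f(x)/f(x)$, and likewise for $x'$. Let $i$ be the path raised by $e$, and let $\cS$ be its stack in column $k$. We split the moves into three groups.

\smallskip
\textit{Jumps of the hole of $\cS$.} Write $y=s-\frac12$. The hole is at $y+1$ in $x$ and at $y$ in $x'$, and its interval $I$ is the same in both. For $w\in I$, let $\phi(w)$ be the value of $f$ at the configuration obtained by placing the hole at $w$, and set
$$\psi(w)=(w-z_k)\,\phi(w).$$
The flip that moves the hole from $w+1$ to $w$ is located at $(k,w+\frac12)$. For $w>z_k$, the condition $\rho\le1$ for this flip reads $\psi(w)\le\psi(w+1)$. For $w\le z_k$ we have $\psi(w)\le0$. Since $\rho_e=1$, we have $y>z_k$, and we may normalize $f$ so that $\psi(y)=\psi(y+1)=1$. Then
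\begin{equation}\label{eq:psi}
\psi(w)\le1\ \text{ for }w<y,\qquad\psi(w)\ge1\ \text{ for }w>y+1 .
\end{equation}
For $w_0\in\{y,y+1\}$ we have
$$\frac{\phi(w)}{\phi(w_0)}=(w_0-z_k)\,\phi(w)=\psi(w)+(w_0-w)\,\phi(w).$$
Thus the two jumps to a position $w\notin\{y,y+1\}$ contribute to the left-hand side of \eqref{eq:key} the amount
\begin{multline*}
\frac{\psi(w)-1+(y-w)\phi(w)}{2|y-w|}-\frac{\psi(w)-1+(y+1-w)\phi(w)}{2|y+1-w|}\\
=\frac{\psi(w)-1}{2}\Big(\frac1{|y-w|}-\frac1{|y+1-w|}\Big).
\end{multline*}
This is non-positive by \eqref{eq:psi}. The two remaining jumps, $x'\to x$ and $x\to x'$, contribute exactly
$$-\frac1{2(d_k+\frac12)}-\frac1{2(d_k-\frac12)}=-\frac{\theta_k}{1-\theta_k^2/4}.$$

\smallskip
\textit{Moves that displace path $i$ in column $m=k\pm1$.} We show that for each of the two values of $m$ their contribution is at most $\theta_m/2$. This is clear if there is no such move, as when path $i$ ends in column $m$, because $\theta_m\ge0$. Otherwise $1\le m\le N-1$ and $d_m>0$. Path $i$ has height $s$ in column $m$, and we distinguish two cases according to its height in column $2m-k$.

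Suppose that this height is $s+\frac12$. Then path $i$ is flexible in column $m$ for $x'$ but not for $x$, and it has a local minimum there. The vertex $(k,s-\frac12)$ is vacant in $x'$, so path $i$ is the lowest path of its stack. The only move that displaces it is therefore the jump of the hole from its current position $s+r$ to $s$. Call $\tilde x'$ the result. The move consists of flips located at $(m,s+j+\frac12)$, $0\le j<r$, so that
$$\frac{f(\tilde x')}{f(x')}\le\prod_{j=0}^{r-1}\frac{d_m+j+1}{d_m+j}=1+r\theta_m .$$
Since the rate is $1/(2r)$, the contribution is at most $\theta_m/2$.

Suppose instead that the height is $s-\frac12$. Then path $i$ is flexible in column $m$ for $x$ but not for $x'$, and it has a local maximum there. The vertex $(k,s+\frac12)$ is vacant in $x$, so path $i$ is the highest path of its stack. The only move that displaces it is the jump of the hole from its current position $s-r$ to $s$. Call $\tilde x$ the result. The move reverses flips located at $(m,s-j-\frac12)$, $0\le j<r$. If $d_m>r$, then
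$$\frac{f(\tilde x)}{f(x)}\ge\prod_{j=0}^{r-1}\frac{d_m-j-1}{d_m-j}=1-r\theta_m .$$
If $d_m\le r$ the same bound holds, because $1-r\theta_m\le0$. This move enters \eqref{eq:key} with a minus sign, so its contribution is again at most $\theta_m/2$.

\smallskip
\textit{All other moves.} Such a move is available from $x$ if and only if it is available from $x'$. It displaces the same vertices at the same rate, and it turns $(x,x')$ into a flip $\tilde e=(\tilde x,\tilde x')$ with the same location. From $\rho_{\tilde e}\le1=\rho_e$ we get $f(\tilde x')/f(x')\le f(\tilde x)/f(x)$, so the contribution is non-positive. Adding up the three groups proves (i).

\smallskip
Under the assumptions of (ii), every flip satisfies $d>\frac12$ in its own column, since its $\rho$ is non-zero. Hence $\psi$ is non-increasing on all of $I$, and the inequalities \eqref{eq:psi} are reversed. As the system is free, the move described in the second group is available whenever $1\le m\le N-1$. All the flips composing it satisfy $d>\frac12$, so the two product bounds hold in the opposite direction and the contribution is at least $\theta_m/2$. For $m\in\{0,N\}$ the contribution is $0=\theta_m/2$. The third group contributes a non-negative amount. This proves (ii).
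\end{proof}

\subsection{A comparison principle}
Now let $z=z(t)$ be continuous on $[0,\infty)$ and differentiable on $(0,\infty)$. For $t>0$, $1\le k\le N-1$ and $s\in[0,R]$, define
\begin{equation}\label{eq:B}
\cB=\Big(1-\frac{\theta_k^2}4\Big)\bar\theta_k-\theta_k-\partial_t\theta_k .
\end{equation}
Given $f>0$, we write $\rho_e(t)=\rho_e(P_tf,z(t))$.

\begin{proposition}\label{prop:comp}
\leavevmode
\begin{enumerate}[(i)]
\item Suppose that $\theta_{k\pm1}\in[0,\infty)$ and $\cB<0$ for all $(t,k,s)$ such that $d_k>\frac12$. If $\rho_e(0)<1$ for all $e$, then $\rho_e(t)<1$ for all $e$ and all $t\ge0$.
\item Suppose that the system is free, and that $d_k>\frac12$ and $\cB>0$ for all $(t,k,s)$. If $\rho_e(0)>1$ for all $e$, then $\rho_e(t)>1$ for all $e$ and all $t\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
There are finitely many flips and the functions $\rho_e$ are continuous. If (i) fails, there is a first time $t>0$ at which $\rho_e(t)=1$ for some $e=(x,x')$. At this time $\rho_{e'}(t)\le1$ for all $e'$, we have $d_k>\frac12$ at the location of $e$, and $\partial_t\log\rho_e\ge0$. On the other hand, Lemma \ref{lem:key}(i) applied to $g=P_tf$ gives
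$$\partial_t\log\rho_e=\frac{\cL g(x')}{g(x')}-\frac{\cL g(x)}{g(x)}-\frac{\partial_t\theta_k}{1-\theta_k^2/4}\le\frac{\cB}{1-\theta_k^2/4}<0,$$
which is a contradiction. Part (ii) follows in the same way from Lemma \ref{lem:key}(ii).
\end{proof}

\section{Gradient estimates}\label{Sec:Grad}

We write $\Lip(u)=\max_e|\nabla_eu|$. The mirror image of a path system in a horizontal line is a path system with the same parameters, and its flips are those of the original system reversed. To prove a bound on $|\nabla_e\log P_tf|$ that depends only on the column of $e$, it is therefore enough to bound $\nabla_e\log P_tf$ from above.

Theorem \ref{th:grad} is a consequence of the next two propositions.

\begin{proposition}\label{prop:reg}
For every non-zero $f\ge0$, and $t_0=256M^2$,
$$\Lip(\log P_{t_0}f)\le\frac1{3M}.$$
\end{proposition}

\begin{proposition}\label{prop:contr}
There is a universal constant $C$ such that, if $f>0$ and $\Lip(\log f)\le\frac1{3M}$, then for all $t\ge N^2$ and all flips $e$ in column $k$,
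$$|\nabla_e\log P_tf|\le C\,\Lip(\log f)\,\sin(\pi k/N)\,e^{-\lambda t}.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:grad}]
Apply Proposition \ref{prop:contr} to the function $P_{t_0}f$ at time $t-t_0\ge N^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reg}}
Since $P_{t_0}f>0$, we may replace $f$ by $f+\delta$ and let $\delta\to0$, and so assume that $f>0$. Take the flat curve
$$z_k(t)=R-\tfrac12\sqrt t,\qquad 1\le k\le N-1 .$$
At time $0$ we have $d_k\le0$, so $\rho_e(0)=0$ for all $e$. When $d_k>\frac12$ we have $\theta_{k\pm1}\in\{0,\theta_k\}$. Moreover $d_k\le\frac12\sqrt t$, which gives
$$-\partial_t\theta_k=\frac{\theta_k^2}{4\sqrt t}\le\frac{\theta_k^3}8 .$$
Therefore $\cB\le-\theta_k^3/4+\theta_k^3/8<0$, and Proposition \ref{prop:comp}(i) applies. At time $t_0$ we have $d_k\ge8M-R\ge7M$ for every flip. By \eqref{eq:logB},
$$\nabla_e\log P_{t_0}f\le\frac2{7M}\le\frac1{3M}.$$
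\qed

\subsection{Proof of Proposition \ref{prop:contr}}
Let $p_k(t)$ solve the discrete heat equation
$$\partial_tp_k=\tfrac12(p_{k-1}+p_{k+1})-p_k,\qquad p_0=p_N=0,$$
with $p_k(0)=1$ for $1\le k\le N-1$. Then $0<p_k\le1$ for these $k$, and
$$p_k(t)=\sum_{j=1}^{N-1}c_j\sin(j\pi k/N)\,e^{-(1-\cos(j\pi/N))t},\qquad|c_j|\le2 .$$
We have $|\sin(j\pi k/N)|\le j\sin(\pi k/N)$ and $\cos(\pi/N)-\cos(j\pi/N)\ge2(j^2-1)/N^2$. Hence
\begin{equation}\label{eq:heat}
p_k(t)\le C\sin(\pi k/N)\,e^{-\lambda t}\qquad\text{for }t\ge N^2 .
\end{equation}

Let $L=\Lip(\log f)$, which we may assume positive. Set $\vartheta_k(t)=3Lp_k(t)\le1/M$ and $z_k=-1/\vartheta_k$. Then $d_k\ge M$, and for $0\le m\le N$,
$$\theta_m=F(\vartheta_m),\qquad F(\vartheta)=\frac{\vartheta}{1+s\vartheta}.$$
The function $F$ is concave, so
$$\bar\theta_k\le\theta_k+F'(\vartheta_k)\Big(\frac{\vartheta_{k-1}+\vartheta_{k+1}}2-\vartheta_k\Big)=\theta_k+\partial_t\theta_k .$$
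Thus $\cB\le-\theta_k^2\,\bar\theta_k/4$, which is negative because $N\ge3$. At time $0$ we have $\theta_k\ge3L/2>L$, so \eqref{eq:logB} shows that $\rho_e(0)<1$ for all $e$. By Proposition \ref{prop:comp}(i) and \eqref{eq:logB},
$$\nabla_e\log P_tf\le2\theta_k\le6Lp_k(t),$$
and we conclude with \eqref{eq:heat}. \qed

\subsection{A reverse estimate}

\begin{proposition}\label{prop:reverse}
For every free system, every $t>0$ and every flip $e$ in column $k$,
$$\min\big\{\nabla_e\log h_t(x^+,\cdot),\ -\nabla_e\log h_t(x^-,\cdot)\big\}\ge\frac1{3M}\sin(\pi k/N)\,e^{-\lambda t}.$$
\end{proposition}

\begin{proof}
By reflection it suffices to consider $x^+$. Let $A(t)$ solve
$$\partial_tA=-\lambda A-3A^3,\qquad A(0)=\frac1{2M}.$$
Then $\partial_tA^{-2}=2\lambda A^{-2}+6$, so that $A^{-2}\le(4M^2+3/\lambda)e^{2\lambda t}\le 9M^2e^{2\lambda t}$. This gives
$$\frac{e^{-\lambda t}}{3M}\le A(t)\le\frac1{2M}.$$
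Set $\vartheta_k=A\sin(\pi k/N)$ and $z_k=R-1/\vartheta_k$. Then $d_k\ge M$, and for $0\le m\le N$,
$$\theta_m=F(\vartheta_m),\qquad F(\vartheta)=\frac{\vartheta}{1-(R-s)\vartheta}.$$
On $[0,\frac1{2M}]$ the function $F$ is convex, with $F'\ge1$ and $\vartheta\le F(\vartheta)\le2\vartheta$. Since $\frac12(\vartheta_{k-1}+\vartheta_{k+1})=(1-\lambda)\vartheta_k$, we find
$$\theta_k-\lambda F'(\vartheta_k)\vartheta_k\le\bar\theta_k\le2\vartheta_k,\qquad\partial_t\theta_k=-(\lambda+3A^2)F'(\vartheta_k)\vartheta_k .$$
Using also $\theta_k^2/4\le A^2$, we obtain
$$\cB\ge3A^2F'(\vartheta_k)\vartheta_k-\frac{\theta_k^2}4\,\bar\theta_k\ge A^2\vartheta_k>0 .$$

Let $f_\beta$ be the probability density with respect to $\mu$ that is proportional to $\exp(\beta\sum_kS_k)$. For large $\beta$ it satisfies $\rho_e(0)>1$ for all $e$. Proposition \ref{prop:comp}(ii) and \eqref{eq:logB} give $\nabla_e\log P_tf_\beta\ge\theta_k\ge\vartheta_k$. Finally, $P_tf_\beta\to h_t(x^+,\cdot)$ as $\beta\to\infty$.
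\end{proof}

\subsection{Consequences for the heat kernel}
From now on, except in Section \ref{sec:lsi}, we assume that $R\le KN$, and the positive constants $c,C$ may depend on $K$. Set
$$v(t)=\frac{\cV}N\,e^{-\lambda t}.$$
Apply Theorem \ref{th:grad} to $f=\mathbf 1_{\{x\}}/\mu(x)$. For $t\ge CN^2$, every $x$, and every flip $e$ in column $k$, we get
\begin{equation}\label{eq:gradh}
|\nabla_e\log h_t(x,\cdot)|\le\frac CN\sin(\pi k/N)\,e^{-\lambda t}.
\end{equation}
Any two configurations are at most $\cV$ flips apart, so $\log h_t(x,\cdot)$ has oscillation at most $Cv(t)$. Since $h_t(x,\cdot)$ has mean one, it follows that
\begin{equation}\label{eq:osc}
\max_{x,y}|\log h_t(x,y)|\le Cv(t)\qquad\text{for }t\ge CN^2 .
\end{equation}

\section{Lower bound on the mixing time}\label{Sec:Lower}

\begin{proposition}\label{prop:lower}
For every free system with $R\le KN$ and all $t\ge CN^2$,
$$d^{\sep}(t)\ge1-e^{-cv(t)},\qquad d^{\TV}(t)\ge1-\frac C{v(2t)} .$$
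\end{proposition}

Let us first deduce the lower bounds in Theorem \ref{th:cutoff}. They are trivial when $t_*$ is at most a constant multiple of $N^2$. Otherwise $\cV\ge N$, and
$$v(2t)\ge\tfrac12e^{2\lambda(t_*-t)},\qquad v(t)\ge\tfrac12e^{\lambda(2t_*-t)}.$$
Proposition \ref{prop:lower} then gives $T^{\TV}(\epsilon)\ge t_*-CN^2$ and $T^{\sep}(\epsilon)\ge2t_*-CN^2$, with $C=C(K,\epsilon)$. The other two bounds follow from $d^{(2)}\ge d^{\TV}$ and $d^{(\infty)}\ge d^{\sep}$.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Set $u_t^\pm=\log h_t(x^\pm,\cdot)$ and $\alpha_t=e^{-\lambda t}/(3M)$. By Jensen's inequality, $\mu(u_t^\pm)\le0$. By Proposition \ref{prop:reverse}, the function $u_t^+-\alpha_t\Phi$ is increasing and $u_t^-+\alpha_t\Phi$ is decreasing.

\smallskip
\textit{Step 1: separation.} The first of these functions is minimal at $x^-$ and the second at $x^+$. Comparing each minimum with the mean gives
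$$u_t^+(x^-)\le-\alpha_t\big(\mu(\Phi)-\Phi(x^-)\big),\qquad u_t^-(x^+)\le-\alpha_t\big(\Phi(x^+)-\mu(\Phi)\big).$$
Both left-hand sides are equal to $\log h_t(x^+,x^-)$. Adding the two inequalities and using \eqref{eq:volume}, we obtain
\begin{equation}\label{eq:sep}
\log h_t(x^+,x^-)\le-cv(t).
\end{equation}
This proves the first bound.

\smallskip
\textit{Step 2: variances.} The FKG inequality gives $\alpha_t\Var_\mu(\Phi)\le\Cov_\mu(u_t^+,\Phi)$. Keep the system fixed and let $t\to\infty$. By \eqref{eq:osc}, $u_t^+=h_t(x^+,\cdot)-1+O(e^{-2\lambda t})$, and so by \eqref{eq:eigen},
$$\Cov_\mu(u_t^+,\Phi)=e^{-\lambda t}\big(\Phi(x^+)-\mu(\Phi)\big)+O(e^{-2\lambda t}).$$
Dividing by $\alpha_t$ and using \eqref{eq:volume}, we conclude that
$$\Var_\mu(\Phi)\le3M\cV .$$
Now let $t\ge CN^2$ and $u\in\{u_t^+,u_t^-\}$. By \eqref{eq:gradh}, the functions $C\alpha_t\Phi+u$ and $C\alpha_t\Phi-u$ are both increasing. Their covariance is non-negative, which means that
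\begin{equation}\label{eq:var}
\Var_\mu(u)\le C^2\alpha_t^2\Var_\mu(\Phi)\le C'v(2t).
\end{equation}

\smallskip
\textit{Step 3: total variation.} By Jensen's inequality, reversibility and \eqref{eq:sep},
$$\mu(u_t^+)+\mu(u_t^-)\le\log\mu\big(h_t(x^+,\cdot)\,h_t(x^-,\cdot)\big)=\log h_{2t}(x^+,x^-)\le-cv(2t).$$
Hence for one of the two states $x\in\{x^+,x^-\}$, the function $u=\log h_t(x,\cdot)$ satisfies $\mu(u)\le-cv(2t)/2$. Consider the event $E=\{u\le-cv(2t)/4\}$. Chebyshev's inequality and \eqref{eq:var} give $\mu(E)\ge1-C/v(2t)$. On the other hand,
$$P_t(x,E)=\mu(e^u\mathbf 1_E)\le e^{-cv(2t)/4}\le\frac{C}{v(2t)}.$$
This proves the second bound.
\end{proof}

\section{Upper bound on the mixing time and logarithmic Sobolev inequality}\label{Sec:Upper}

\subsection{Upper bound on the mixing time}
Consider any path system with $R\le KN$. By reversibility, $\|h_t(x,\cdot)-1\|^2_{L^2(\mu)}=h_{2t}(x,x)-1$. Therefore \eqref{eq:osc} gives, for $t\ge CN^2$,
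$$d^{\sep}(t)\le d^{(\infty)}(t)\le e^{Cv(t)}-1,\qquad d^{\TV}(t)\le d^{(2)}(t)\le\big(e^{Cv(2t)}-1\big)^{1/2}.$$
Since $v(t)\le e^{-\lambda(t-2t_*)}$ and $v(2t)\le e^{-2\lambda(t-t_*)}$, this proves the first part of Theorem \ref{th:regions}. Together with Section \ref{Sec:Lower}, it completes the proof of Theorem \ref{th:cutoff}. \qed

\subsection{Proof of Corollary \ref{cor:wilson}}
The discrete time chain has transition matrix $I+\cL/q$, where $q=n(N-1)$ is the number of interior vertices of the paths. Each vertex can move in at most one direction, so the chain is lazy. To an eigenvalue $-\gamma$ of $\cL$ there thus corresponds an eigenvalue $1-\gamma/q\in[0,e^{-\gamma/q}]$. When the spectrum is non-negative, both $d^{(2)}$ and $d^{(\infty)}$ are determined by the diagonal of the kernel, which is increasing in each eigenvalue. Hence these two distances after $m$ steps are at most their continuous time values at time $m/q$. This transfers the upper bounds.

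Conversely, $P_t$ is the transition matrix after a Poisson number of steps with mean $qt$. The distances $d^{\TV}$ and $d^{\sep}$ are convex in the kernel, non-increasing in time and bounded by one. Either of them therefore satisfies
$$d_{\rm cont}(t)\le d_{\rm disc}(m)+\mathbb P\big(\mathrm{Poisson}(qt)<m\big).$$
For $t=O(N^2\log N)$ and $m=\lfloor q(t-N^2)\rfloor$, the last probability tends to zero by Chebyshev's inequality. This transfers the lower bounds.

The two mixing times are thus $qt_*+O(qN^2)$ and $2qt_*+O(qN^2)$. It remains to substitute $N=2\ell$, $n=\ell$ and $\cV=\ell^3$. \qed

\subsection{Proof of the logarithmic Sobolev inequality}\label{sec:lsi}
Here the path system is arbitrary and all constants are universal. Since $\lambda\ge2M^{-2}$, Theorem \ref{th:grad} and Proposition \ref{prop:contr} allow us to choose $T=CM^2$ such that, for all $g>0$,
\begin{align}
&\Lip(\log P_Tg)\le\frac1{3M},\label{eq:T1}\\
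&\Lip(\log P_Tg)\le\frac14\Lip(\log g)\qquad\text{if }\Lip(\log g)\le\frac1{3M}.\label{eq:T2}
\end{align}

We claim that $P_T$ has norm one from $L^2(\mu)$ to $L^4(\mu)$. Let $f$ maximize $\|P_Tf\|_4$ under the constraint $\|f\|_2=1$. Since $|P_Tf|\le P_T|f|$, we may take $f\ge0$. The Euler--Lagrange equation reads
\begin{equation}\label{eq:EL}
P_T\big((P_Tf)^3\big)=\|P_Tf\|_4^4\;f .
\end{equation}
In particular $f>0$, and by \eqref{eq:T1} the quantity $L=\Lip(\log f)$ is at most $1/(3M)$. By \eqref{eq:T2},
$$\Lip\big(\log(P_Tf)^3\big)\le\tfrac34L\le\frac1{3M}.$$
A second application of \eqref{eq:T2}, combined with \eqref{eq:EL}, gives $L\le\frac3{16}L$. So $f$ is constant, and the claim follows.

The rest of the argument is classical, see \cite[Theorem 3.9]{DSC96}. Since $\cL$ is self-adjoint, Stein's interpolation theorem gives $\|P_{uT}f\|_{4/(2-u)}\le\|f\|_2$ for all $f$ and all $u\in[0,1]$. Differentiating at $u=0$ yields
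$$\Ent_\mu(f^2)\le4T\,\mu\big(f(-\cL f)\big).$$
This is \eqref{eq:lsi}, and the proof of Theorem \ref{th:regions} is complete. \qed

\end{document}
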